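# Gapped spin chains have particles: isolated bands, two-particle completeness, and stability

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a finite-range, translation-invariant quantum spin chain whose translation-invariant ground state is unique and has gap $\Delta>0$. We prove that its spectrum outside the multi-particle region consists of isolated analytic bands of finite multiplicity. We prove asymptotic completeness below energy $3\Delta$ and show that the constant $3$ is optimal. We also prove that the gap and the uniqueness of the ground state survive all small finite-range perturbations. No weak coupling, integrability or frustration-freeness is assumed. The results apply to the AKLT and spin-1 Heisenberg chains.

## 1. Results

Let $\mathfrak A$ be the quasi-local algebra of finite-dimensional spins on $\mathbb Z^d$, and write $A(x)$ for the translate of $A$ by $x$. Fix a local self-adjoint $h$, and put $\delta(A)=\sum_x[h(x),A]$ and $\alpha_t=e^{it\delta}$. A state $\omega$ is a *ground state* if $\omega(A^*\delta(A))\ge0$ for all local $A$. It is *gapped* if
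$$\omega(A^*\delta(A))\ge\Delta\big(\omega(A^*A)-|\omega(A)|^2\big)$$
for some $\Delta>0$. We always take the largest such $\Delta$.

Let $\omega$ be a translation-invariant gapped ground state. It is pure. On its GNS space $(\mathcal H,\Omega)$, space-time translations act by
$$U(t,x)=e^{i(tH-x\cdot\mathbf k)}=\int_{\mathbb R\times\mathbb T^d} e^{i(Et-k\cdot x)}\,dP(E,k).$$
The excitation spectrum is $\Sigma=\operatorname{supp}P\cap\{E>0\}$. It contains the closed set $\Sigma+\Sigma$ [BDN], the multi-particle region, which starts at energy $2\Delta$. Our hypothesis is:

**(U)** $d=1$, there is exactly one translation-invariant ground state $\omega$, and it is gapped.

**Theorem 1 (particles).** *Assume (U). Every point of $\Sigma\setminus(\Sigma+\Sigma)$ has an open neighbourhood $J\times V$ such that*
$$P(J\times V)\mathcal H\cong L^2(V;\mathbb C^\nu),\qquad \mathbf k\cong k,\qquad H\cong\operatorname{diag}(\lambda_1(k),\dots,\lambda_\nu(k)),$$
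*with $1\le\nu<\infty$ and real-analytic branches $\lambda_a$. In particular, the spectrum in $[\Delta,2\Delta)$, which is nonempty, consists of such bands.*

Let $\mathcal H_b$ be the closed span of the spaces $P(Z)\mathcal H$, where $Z$ is a Borel set containing countably many energies for each $k$. It consists of the vacuum, the single particles and the bound states. Let $\mathcal H_n^{\rm out}$ be the closed span of the outgoing $n$-particle Haag–Ruelle states, defined in §6.

**Theorem 2 (completeness and its limit).**

*(a) Under (U), $P(E<3\Delta)\mathcal H\subset\mathcal H_b\oplus\mathcal H_2^{\rm out}$. The same holds for incoming states.*

*(b) For every $\epsilon>0$, some chain satisfying (U) has a nonzero vector in $P(E<(3+\epsilon)\Delta)\mathcal H$ that is orthogonal to $\mathcal H_b$ and to all $\mathcal H_n^{\rm out}$, $n\ge2$.*

**Theorem 3 (stability).** *Assume (U). For each $R$ there are $\epsilon_0,C>0$ with the following property. Let $v_x$ be self-adjoint and supported within distance $R$ of $x$, with $\sup_x\|v_x\|\le\epsilon\le\epsilon_0$. Then $\sum_x(h(x)+v_x)$ has exactly one ground state among all states, and its gap is at least $(1-C\epsilon)\Delta>0$.*

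The AKLT chain satisfies (U) [AKLT]. So does the spin-1 Heisenberg antiferromagnet, by [Ta, Theorem 2.1], which builds on the computer-assisted proof of the Haldane gap [O1]. This gives:

**Corollary.** *Both chains, and all their sufficiently small translation-invariant perturbations of a given range, have a unique ground state and an isolated particle band at the gap. They are asymptotically complete below three times the gap.*

We do not determine the spin or the shape of the lowest band.

### Previous results

Whether a gap forces particles is a question going back to Haag and Swieca [HS]. Outside solvable and particle-conserving models, isolated shells were known at weak coupling [GJS, MM, Ya]. One was recently obtained for the continuum $O(3)$ model, using Euclidean symmetry and correlation inequalities [O2]. The general theory of excitations in spin systems [Hae, BDN, Dy2] assumes an isolated shell.

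Two-particle completeness was known in special settings, such as weakly coupled $P(\phi)_2$ [SZ] and the Heisenberg ferromagnet [GS]. The model-independent results [DG, Dy2] identify the states seen by asymptotic detectors. They do not show that every unbound state is seen.

General stability theorems require frustration-freeness together with local gap and local order conditions [BHM, MZ, NSY2], or a free-fermion structure [DS]. For the Heisenberg chain, [Ta] treats small anisotropies and leaves uniqueness among all ground states open.

To my knowledge Theorems 1–3 are new, and Theorems 1 and 2(a) are new even for the AKLT chain.

### Method

The key idea comes from Dybalski's work on relativistic field theory [Dy1]. He splits observables according to their Arveson spectrum and postulates that the part with nearly zero energy transfer is integrable over space (his Condition $L^{(1)}$). The energy density then acts as a detector that no excited state can escape, so the asymptotic functionals of [BPS] are nonzero.

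We prove a lattice form of this condition from (U). We then show that nonvanishing of the resulting functionals forces discrete bands and completeness.

## 2. Preliminaries

Let $\Lambda_{x,r}$ be the ball of radius $r$ about $x$. Put
$$\|A\|_m=\|A\|+\sup_{r\ge0}(1+r)^m\operatorname{dist}(A,\mathfrak A_{\Lambda_{0,r}}),\qquad \|A\|_{m,x}=\|A(-x)\|_m .$$
The almost local algebra $\mathfrak A_\infty$ consists of the $A$ for which all these norms are finite. A family $(A_x)$ is *uniform* if $\sup_x\|A_x\|_{m,x}<\infty$ for every $m$. Clearly
$$\|A\|_m\le\|A\|+(\|A\|\,\|A\|_{2m})^{1/2}.\tag{1}$$
Hence local operators are dense in $\mathfrak A_\infty$, and a set bounded in all these norms is precompact in each.

We use the following known results.

**(F1) Quasi-locality** [NSY1]. For each $m$ there are $m',C$ with
$$\|\alpha_t(A)\|_{m,x}\le C(1+|t|)^{m'}\|A\|_{m',x}.$$
This holds for every bounded finite-range interaction, with constants depending only on its range and strength. Likewise $\|\gamma^{\pm1}(A)\|_{m,x}\le C\|A\|_{m',x}$ if $\gamma$ is generated in time at most $1$ by $\sum_xG_x(s)$, where $(G_x(s))$ is uniform with bounds independent of $s$. The constants depend only on those bounds.

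**(F2) Clustering** [HK; BDN, §2]. For $A\in\mathfrak A_X$ and $B\in\mathfrak A_Y$,
$$|\omega(AB)-\omega(A)\omega(B)|\le C\|A\|\|B\|\min(|X|,|Y|)\,e^{-\mu\operatorname{dist}(X,Y)}.$$

**(F3) Variational principle** [BR, Theorem 6.2.58]. A translation-invariant state $\varphi$ is a ground state if and only if it minimizes $\varphi(h)$ among such states.

**(F4) Short-range entanglement** [DFC, Theorem 2.1]. For a gapped ground state $\omega$ of a bounded finite-range chain, there is an automorphism $\beta$ such that $\omega\circ\beta$ is a pure product state. It is generated in unit time by an exponentially decaying time-dependent interaction.

Write $\operatorname{Sp}A\subset\mathbb R\times\mathbb T^d$ for the Arveson spectrum of $A$ under space-time translations [BDN, §3]. We have $\operatorname{Sp}A^*=-\operatorname{Sp}A$ and, for compact $K$,
$$A\,P(K)\mathcal H\subset P(K+\operatorname{Sp}A)\mathcal H .$$
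For $f\in C_c^\infty(\mathbb R\times\mathbb T^d)$, smearing $A\in\mathfrak A_\infty$ with the Fourier transform of $f$ gives $A[f]\in\mathfrak A_\infty$ with
$$A[f]\Omega=f(H,\mathbf k)A\Omega,\qquad \operatorname{Sp}A[f]\subset\operatorname{supp}f.$$
The elements of $\mathfrak A_\infty$ with compact Arveson spectrum form a norm-dense $*$-algebra $\mathfrak A_c$. By (F1), $\mathcal D=\mathfrak A_\infty\Omega$ is a core for $H$.

By (F2) and the Schur test there are $m,C$ such that
$$F(A,\psi):=\sum_x|\langle A(x)\Omega,\psi\rangle|^2\le C\|A\|_m^2\|\psi\|^2\tag{2}$$
whenever $\omega(A)=0$ or $\psi\perp\Omega$. Call a sequence of unit vectors $\psi_j\perp\Omega$ *escaping* if $F(A,\psi_j)\to0$ for all $A\in\mathfrak A_\infty$. By (2), it suffices to test this on a countable basis of the local operators with $\omega(A)=0$.

Put $\mathcal L=\{D\in\mathfrak A_\infty:D\Omega=0\}$ and $\mathcal Z=\mathcal L\cap\mathcal L^*$. Fix a real Schwartz function $g$ with $\int g=1$ and Fourier support in $(-\Delta/2,\Delta/2)$. The energy density
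$$e=\int g(t)\,\alpha_t(h-\omega(h))\,dt$$
is self-adjoint and lies in $\mathcal Z\cap\mathfrak A_c$. For $A\in\mathfrak A_\infty$ we have $\sum_x[e(x),A]=\int g(t)\,\alpha_t\delta\alpha_{-t}(A)\,dt=\delta(A)$. Therefore
$$H=\sum_xe(x)\quad\text{on }\mathcal D.\tag{3}$$

Write $\langle A\rangle_\psi=\langle\psi,A\psi\rangle$. Two conditions organize the proof.

**(L)** There are $m,C$ such that $\sum_x|\langle W(x)\rangle_\psi|\le C\|W\|_m\|H^{1/2}\psi\|^2$ for all $W\in\mathcal Z$ and $\psi\in D(H^{1/2})$.

**(N)** For each $E_*$, every weak\* limit of normal states supported in $P(E\le E_*)\mathcal H$ is normal.

Condition (L) is our version of Dybalski's condition. Condition (N) says that no other superselection sector can be reached at bounded energy.

**Theorem 4.** *In any dimension, a translation-invariant gapped ground state satisfying (L) and (N) satisfies the conclusion of Theorem 1, with the diagonal matrix replaced by a real-analytic Hermitian matrix.*

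## 3. Proof of (L) and (N) for chains

Assume (U) and take $\beta$ from (F4). Let $p_x$ be the rank-one projections defining the product state, and put
$$\mathfrak B_X=\beta(\mathfrak A_X),\quad n_x=\beta(1-p_x),\quad N_X=\sum_{x\in X}n_x,\quad N=N_{\mathbb Z},\quad \Pi_X=\prod_{x\in X}(1-n_x).$$
Then $\langle N\rangle_\psi<\infty$ for $\psi\in\mathcal D$, since $n_xA\Omega=[n_x,A]\Omega$.

Let $\mathbb E_X:\mathfrak A\to\mathfrak B_X$ evaluate the factors outside $X$ in $\omega$. Thus $\Pi_{X^c}A\Pi_{X^c}=\mathbb E_X(A)\Pi_{X^c}$, and $\mathbb E_X$ preserves the property $W\Omega=W^*\Omega=0$.

If $X$ is finite and $W\in\mathfrak B_X\cap\mathcal Z$, then $W=(1-\Pi_X)W(1-\Pi_X)$. So every positive functional $\varphi$ satisfies
$$|\varphi(W)|\le\|W\|\,\varphi(N_X).\tag{4}$$

For $W_x\in\mathcal Z$, write $W_x=\sum_{r\ge0}W_{x,r}$, where
$$W_{x,r}=(\mathbb E_{\Lambda_{x,r}}-\mathbb E_{\Lambda_{x,r-1}})W_x\in\mathfrak B_{\Lambda_{x,r}}\cap\mathcal Z,\qquad \Lambda_{x,-1}=\emptyset .$$
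By (F1), for each $l$ there are $m,C$ with $\|W_{x,r}\|\le C(1+r)^{-l}\|W_x\|_{m,x}$. With (4) this gives, for a fixed $m$,
$$\sum_x|\varphi(W_x)|\le C\,\sup_x\|W_x\|_{m,x}\;\varphi(N).\tag{5}$$
We write $e_{x,r}$ for the pieces of $e(x)$.

**Proposition 5.** *There is $c>0$ such that $H\ge cN$ as quadratic forms.*

*Proof.* For a finite interval $I$, put $H_I=\sum_x\mathbb E_I(e(x))\in\mathfrak B_I$. The terms decay rapidly in $\operatorname{dist}(x,I)$, uniformly in $I$, because $\mathbb E_I(e_{x,r})=0$ when $\Lambda_{x,r}$ misses $I$. By (3), $\langle H_I\rangle_\psi=\langle H\rangle_\psi$ for $\psi\in\mathfrak B_I\Omega$. The algebra $\mathfrak B_I$ acts faithfully on this space.

Let $c_\ell$ be the largest constant such that $H_I\ge c_\ell N_I$ for all intervals of length $\ell$.

*Step 1: $\ell c_\ell\to\infty$.* Suppose not. Then for some $M$ and a sequence $\ell\to\infty$, there are intervals $I$ of length $\ell$ and unit vectors $\psi\in\mathfrak B_I\Omega$, orthogonal to $\Omega$, with
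$$\Delta\le\langle H\rangle_\psi\le M\ell^{-1}\langle N_I\rangle_\psi\le M.\tag{6}$$
Along a subsequence, the states $\varphi_\ell(A)=\ell^{-1}\sum_{x\in I}\langle A(x)\rangle_\psi$ converge to a translation-invariant state $\varphi$. Since $\varphi_\ell(e)=\ell^{-1}(\langle H\rangle_\psi+O(1))$, we have $\varphi(e)=0$.

Every translation-invariant state vanishes on $\delta(h)=\sum_x[h(x),h]$, because the terms $x$ and $-x$ cancel. So $\varphi(\alpha_t(h))$ is constant, and $\varphi(h)-\omega(h)=\varphi(e)=0$. By (F3) and (U), $\varphi=\omega$.

The set $\{n_x(-x):x\in\mathbb Z\}$ is norm precompact. Choose a finite $\epsilon$-net $a_1,\dots,a_s$ in it. Then $a_i\ge0$, $\omega(a_i)=0$ and $n_x\le\epsilon+\sum_ia_i(x)$. Hence
$$\ell^{-1}\langle N_I\rangle_\psi\le\epsilon+\sum_i\varphi_\ell(a_i)\to\epsilon .$$
This contradicts (6) when $\epsilon<\Delta/M$.

*Step 2: averaging, in the spirit of Knabe [Kn].* Let $\psi\in\mathcal D$, and partition $\mathbb Z$ into intervals $I$ of length $\ell$. The operator $e_{x,r}-\sum_I\mathbb E_I(e_{x,r})$ vanishes unless the partition cuts $\Lambda_{x,r}$. By (4), its expectation has modulus at most $2\|e_{x,r}\|\langle N_{\Lambda_{x,r}}\rangle_\psi$.

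At most $2r$ of the $\ell$ shifts of the partition cut this ball. Averaging over the shifts gives
$$\langle H\rangle_\psi\ge(c_\ell-b/\ell)\langle N\rangle_\psi,\qquad b=\sum_r4r(2r+1)\sup_x\|e_{x,r}\|<\infty.$$
Choose $\ell$ with $\ell c_\ell>b$. Fatou's lemma extends the bound to $D(H^{1/2})$. ∎

Condition (L) follows from (5) and Proposition 5.

For (N), let $\varphi$ be a limit of the kind described there. Then $\sum_x\varphi(n_x)\le E_*/c$. For finite $X\subset Y$ and $A\in\mathfrak B_Y$, we have $\Pi_{Y\setminus X}A\Pi_{Y\setminus X}=\mathbb E_X(A)\Pi_{Y\setminus X}$. Cauchy–Schwarz gives
$$\|\varphi-\varphi\circ\mathbb E_X\|\le3\,\varphi(N_{X^c})^{1/2}.$$
The states $\varphi\circ\mathbb E_X$ are normal, and hence so is their norm limit $\varphi$.

## 4. The energy density detects every excitation

In §§4 and 5 the dimension is arbitrary, and we assume (L) and (N). Applying (L) to $D^*D$ gives
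$$\sum_x\|D(x)\psi\|^2\le C\|D\|_m^2\|H^{1/2}\psi\|^2\qquad(D\in\mathcal L).\tag{7}$$

For self-adjoint $W\in\mathcal Z$, put $s_\epsilon(W)=\epsilon\sin(W/\epsilon)$. The inequality $\|e^{iX}-e^{iY}\|\le\|X-Y\|$ shows that $\|s_\epsilon(W)\|_{l}\le\|W\|_{l}$ for all $l$. Also $\|s_\epsilon(W)\|\le\epsilon$. Thus $s_\epsilon(W)\in\mathcal Z$ and, by (1),
$$\|s_\epsilon(W)\|_m\to0\qquad(\epsilon\to0).\tag{8}$$

Since $u-\sin u\le u^2$, we have $e\le s_\epsilon(e)+e^2/\epsilon$. Sum over translates and use (3). For small $\epsilon$, (L) and (8) bound the first sum by $H/2$. Hence, for some $c>0$,
$$\sum_x\|e(x)\psi\|^2\ge c\|H^{1/2}\psi\|^2.\tag{9}$$
By (7), this extends from $\mathcal D$ to $D(H^{1/2})$.

**Lemma 6 (detection).** *Let $\psi_j\perp\Omega$ be unit vectors in $P(E\le E_*)\mathcal H$. There is $D\in\mathcal L\cap\mathfrak A_c$ with the following property. Whenever $D^*\Omega=\sum_aA_a\Omega$ is a finite sum with $A_a^*\in\mathcal L$, some $a$ satisfies*
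$$\sum_x\|A_a(x)^*\psi_j\|^2\not\to0.$$

*Proof.* Taking limits along a free ultrafilter, define a positive form on $\mathcal L$ by
$$(D,D')=\lim_j\sum_x\langle D(x)\psi_j,D'(x)\psi_j\rangle .$$
It is finite by (7). Let $[D]$ be the class of $D$ in the associated Hilbert space. The formula $\rho(A)[D]=[AD]$ extends to a representation of $\mathfrak A$.

By (9), $\xi=[e]\neq0$. The functional $\langle\xi,\rho(\cdot)\xi\rangle$ is the limit of the sums over $x$ of the vector functionals of $e\,U(0,-x)\psi_j$. These vectors have energy at most $E_*+\Delta$, so the functional is normal by (N).

The restriction of $\rho$ to $\overline{\rho(\mathfrak A)\xi}$ is therefore a multiple of the irreducible vacuum representation. In particular, this subspace contains a unit vector $\eta$ inducing $\omega$. By density, $\langle\eta,[D]\rangle\ne0$ for some $D=Ae$ with $A\in\mathfrak A_c$.

We claim that $\eta\perp[W]$ for all $W\in\mathcal Z$. We may assume $W=W^*$. Then
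$$W=QW+s_\epsilon(W),\qquad Q=1-\int_0^1\cos(uW/\epsilon)\,du .$$
Here $Q=Q^*\in\mathcal Z$, so $\rho(Q)\eta=0$. Thus $\langle\eta,[W]\rangle=\langle\eta,[s_\epsilon(W)]\rangle$, which tends to $0$ by (7) and (8).

Finally, $D-\sum_aA_a^*\in\mathcal Z$. Hence $\sum_a\langle\eta,[A_a^*]\rangle\neq0$, and some $[A_a^*]$ is nonzero. ∎

**Proposition 7.** *Let $K\subset\{E>0\}$ be compact and disjoint from $\Sigma+\Sigma$. There are finitely many local $A_1,\dots,A_n$ with $\omega(A_i)=0$ such that*
$$\|\psi\|^2\le\sum_{i=1}^nF(A_i,\psi)\qquad(\psi\in P(K)\mathcal H).\tag{10}$$

*Proof.* Suppose not. Apply the failure of (10) to the first $j$ elements of a basis, each multiplied by $j$. This gives an escaping sequence $\psi_j\in P(K)\mathcal H$. Take $D$ from Lemma 6.

The vector $D^*\Omega$ is orthogonal to $\Omega$, so its spectral support is a compact set $Z\subset\Sigma$. By hypothesis, $Z$ misses the closed set $K-\Sigma$. Choose $f\in C_c^\infty$ equal to $1$ on $Z$ and supported in $\{E>0\}\setminus(K-\Sigma)$.

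Put $A=D^*[f]$. Then $A\Omega=D^*\Omega$ and $A^*\in\mathcal L$. Since $K-\operatorname{supp}f$ misses $\Sigma$, each $A(x)^*\psi_j$ is a multiple of $\Omega$. Therefore
$$\sum_x\|A(x)^*\psi_j\|^2=F(A,\psi_j)\to0,$$
contradicting Lemma 6. ∎

## 5. Analytic bands: proof of Theorems 4 and 1

Let $(E_0,k_0)\in\Sigma\setminus(\Sigma+\Sigma)$. Choose an open rectangle $J\times V$ around it whose closure satisfies the hypothesis of Proposition 7, and take the resulting $A_i$.

By the Lieb–Robinson bound and (F2), the matrix $\Gamma_{ij}(t,x)=\langle A_i\Omega,U(t,x)A_j\Omega\rangle$ satisfies
$$\|\Gamma(t,x)\|\le C\min(1,e^{-\mu(|x|-v|t|)})$$
for some $\mu,v>0$. So $\hat\Gamma(t,k)=\sum_xe^{ik\cdot x}\Gamma(t,x)$ is holomorphic for $|\operatorname{Im}k|<\mu/2$, and
$$\|\hat\Gamma(t,k)\|\le C(1+|t|)^de^{v|t||\operatorname{Im}k|}.\tag{11}$$

For real $k$ it is positive definite in $t$. Thus $\hat\Gamma(t,k)=\int e^{iEt}d\mu_k(E)$, where the positive matrix measures $\mu_k$ depend weakly continuously on $k$. With $dk$ the normalized Haar measure,
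$$\langle A_i\Omega,dP(E,k)A_j\Omega\rangle=d\mu_k^{ij}(E)\,dk.$$
By weak continuity, $\operatorname{supp}\mu_k\times\{k\}\subset\Sigma$ for every $k$.

**Discreteness.** For bounded real $f$ on $J$, extended by zero, define
$$T_f:L^2(V;\mathbb C^n)\to P(J\times V)\mathcal H,\qquad T_fu=\sum_iu_i(\mathbf k)f(H)A_i\Omega .$$
Put $T=T_1$. The operator $T_f^*T_{f'}$ is multiplication by $\mu_k(ff')$. By Parseval's identity, (10) says that $TT^*\ge1$.

Hence $T_f^*TT^*T_f\ge T_f^*T_f$, that is, $\mu_k(f)^2\ge\mu_k(f^2)$. For $f\in C_c(J)$ this holds at every $k\in V$, by continuity. Letting $f\uparrow1_O$ gives:
$$\mu_k(O)\text{ has no eigenvalue in }(0,1),\quad\text{for all open }O\subset J\text{ and }k\in V.\tag{12}$$

Suppose $(E,k_0)\in\Sigma$ with $E\in J$, and let $O\subset J$ be an open neighbourhood of $E$. By (10), $\mu_k(O)\neq0$ for some $k$ arbitrarily close to $k_0$. By (12) and weak continuity, $\operatorname{tr}\mu_{k_0}(\bar O)\ge1$. Therefore $\operatorname{tr}\mu_{k_0}(\{E\})\ge1$, and there are only finitely many such $E$.

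We can thus shrink $J$, and then $V$, so that $\partial J\times\bar V$ misses $\Sigma$.

**Analyticity.** Let $G(z,k)=\int(z-E)^{-1}d\mu_k(E)$. For $\pm\operatorname{Im}z>0$,
$$G(z,k)=-i\int_0^{\pm\infty}e^{izt}\,\hat\Gamma(-t,k)\,dt.$$
By (11), these formulas define holomorphic functions in the opposite wedges
$$\pm\operatorname{Im}z>2v|\operatorname{Im}k|,\qquad|\operatorname{Im}k|<\mu/2,$$
with polynomial growth at the real edge. Their distributional boundary values agree off $\Sigma$. By the edge-of-the-wedge theorem [SW, §2-5], $G$ is holomorphic near every real point outside $\Sigma$.

Integrate $G$ and $zG$ over the circle with diameter $J$. This shows that
$$S(k)=\mu_k(J),\qquad S_1(k)=\int_JE\,d\mu_k(E)$$
are real-analytic near $k_0$. By (12), $S(k)$ has locally constant rank $\nu$. Its range projection, and $S(k)^{-1/2}$ on that range, are analytic.

Since $T^*T=S$ and $TT^*\ge1$, the map $TS^{-1/2}$ is unitary from $\int_V^\oplus\operatorname{Ran}S(k)\,dk$ onto $P(J\times V)\mathcal H\neq0$. It carries $S^{-1/2}S_1S^{-1/2}$ to $H$. Shrinking $V$ and choosing an analytic orthonormal frame proves Theorem 4.

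For $d=1$, Rellich's theorem diagonalizes this matrix analytically. Together with §3, this proves Theorem 1. ∎

For later use, note the form of the unitary in Theorem 1. It is
$$w\mapsto T\Big(\sum_aw_au^a\Big),\quad\text{with inverse}\quad w_a(k)=u^a(k)^*(T^*\psi)(k),\tag{13}$$
where the vectors $u^a(k)\in\mathbb C^n$ are analytic in $k$.

## 6. Scattering: proof of Theorem 2

A *wave packet* is a triple $(A,\lambda,\chi)$. Here $\lambda,\chi\in C^\infty(\mathbb T;\mathbb R)$, and $A\in\mathfrak A_c$ satisfies $\operatorname{Sp}A\subset\{E>0\}$ and $HA\Omega=\lambda(\mathbf k)A\Omega$. Its *velocity interval* is the convex hull of $\lambda'(\operatorname{supp}\chi)$. Put
$$A^t=\sum_x\Big(\int e^{ikx-it\lambda(k)}\chi(k)\,dk\Big)A(x).$$
The outgoing $n$-particle states are the limits $\lim_{t\to\infty}e^{itH}A_1^t\cdots A_n^t\Omega$, for packets with pairwise disjoint velocity intervals. The spaces $\mathcal H_n^{\rm out}$ and $\mathcal H_b$ are $U$-invariant.

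### 6.1 Two packets

Let $(A,\lambda_1,\chi_1)$ and $(B,\lambda_2,\chi_2)$ be wave packets. Define $\mathcal J=\mathcal J_{A,B}$ on the standard basis of $\ell^2(\mathbb Z^2)$ by
$$\mathcal J|x,y\rangle=A(x)B(y)\Omega .$$
Its range has bounded energy and is orthogonal to $\Omega$. By (2) and (7), $\|\mathcal J^*\psi\|\le C\|H^{1/2}\psi\|$, so $\mathcal J$ is bounded.

Let $H_0$ and $\chi$ be the Fourier multipliers $\lambda_1(k_1)+\lambda_2(k_2)$ and $\chi_1(k_1)\chi_2(k_2)$. Put $\mathcal R=H\mathcal J-\mathcal JH_0$, $r=x-y$ and $\langle r\rangle=1+|r|$.

Write $\lambda_1(k)=\sum_zc_ze^{-ikz}$. Then $Y=\delta(A)-\sum_zc_zA(z)$ lies in $\mathcal L$, and
$$\mathcal R|y+r,y\rangle=Y(y+r)B(y)\Omega=C_r(y)\Omega,\qquad C_r=[Y(r),B].$$
Here $\omega(C_r)=0$. By almost locality and (1), $\|C_r\|_m=O(|r|^{-\infty})$ for every $m$. So (2) gives
$$\|\langle r\rangle^2\mathcal R^*\psi\|^2=\sum_r\langle r\rangle^4F(C_r,\psi)\le C\|\psi\|^2.\tag{14}$$

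Suppose now that the velocity intervals are disjoint, say $\lambda_1'(k_1)-\lambda_2'(k_2)\ge2\sigma>0$ on $\operatorname{supp}\chi$. In the opposite case, replace $r$ by $-r$.

At total momentum $q$, the operator $e^{-isH_0}\chi$ is convolution in $r$ with
$$\int e^{ikr-is(\lambda_1(k)+\lambda_2(q-k))}\chi_1(k)\chi_2(q-k)\,dk .$$
By non-stationary phase, this kernel is $O((|s|+|r|)^{-\infty})$ for $r/s\le\sigma$, uniformly in $q$. Put $Q_+=1_{r>0}$ and $Q_-=1-Q_+$. Splitting the weights at $|r|=\sigma s/2$ gives, for $s\ge0$,
$$\|Q_\pm e^{\pm isH_0}\chi\langle r\rangle^{-2}\|+\|\langle r\rangle^{-2}e^{-isH_0}\chi\langle r\rangle^{-2}\|\le C\langle s\rangle^{-2}.\tag{15}$$

By Cook's method, (14) and (15) give the strong limit
$$\mathcal W=\lim_{t\to\infty}e^{itH}\mathcal Je^{-itH_0}\chi .$$
The ranges of these operators span $\mathcal H_2^{\rm out}$. Each $\mathcal W$ intertwines free and interacting space-time translations. The map $(k_1,k_2)\mapsto(\lambda_1+\lambda_2,k_1+k_2)$ has nonzero Jacobian on $\operatorname{supp}\chi$, so $P(Z)\mathcal W=0$ for Lebesgue-null $Z$. Hence $\mathcal H_2^{\rm out}\perp\mathcal H_b$.

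The next lemma is a version of Enss's argument [En].

**Lemma 8.** *Let $\psi\perp\mathcal H_2^{\rm out}$ and $\psi_t=e^{-itH}\psi$. If $t_j\to\infty$ and $\psi_{t_j}$ is escaping, then $\chi\mathcal J^*\psi_{t_j}\to0$.*

*Proof.* The function $b(t)=\|\langle r\rangle^2\mathcal R^*\psi_t\|$ is bounded. Since $F(C_r,\psi_{t_j+s})=F(\alpha_s(C_r),\psi_{t_j})$, dominated convergence in (14) gives $b(t_j+s)\to0$ for each $s$.

Put $\phi_t=\chi\mathcal J^*\psi_t$. Then
$$\frac d{dt}e^{itH_0}\phi_t=-ie^{itH_0}\chi\mathcal R^*\psi_t,$$
and $e^{itH_0}\phi_t\to\mathcal W^*\psi=0$ weakly. Integrate over $[t,\infty)$ to estimate $Q_+\phi_t$, and over $[0,t]$ to estimate $Q_-\phi_t$. By (15),
$$\|\phi_t\|\le\|Q_-e^{-itH_0}\chi\mathcal J^*\psi\|+C\int_{\mathbb R}\langle s\rangle^{-2}b(t+s)\,ds.$$
The first term tends to $0$ by (15) and density. The second tends to $0$ along $t_j$. ∎

### 6.2 Proof of Theorem 2(a)

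Suppose the assertion fails. Then there is a nonzero $\psi\perp\mathcal H_b\oplus\mathcal H_2^{\rm out}$ with energy at most $3\Delta-2\kappa$, for some $0<\kappa<\Delta$. Put
$$E_1=2\Delta-\kappa,\qquad K_1=\Sigma\cap\{E\le E_1\}.$$

*Step 1: removing thresholds.* Cover $K_1$ by finitely many rectangles from Theorem 1. Choose them so that each branch $\lambda_a$ is analytic near the closure $\bar V_a$ of its momentum arc, and extend the branches smoothly to $\mathbb T$. The set
$$\mathcal T=\{(\lambda_a(k)+\lambda_b(k'),\,k+k'):\ k\in\bar V_a,\ k'\in\bar V_b,\ \lambda_a'(k)=\lambda_b'(k')\},$$
with $a,b$ running over all these branches, is compact. At each total momentum it contains finitely many energies, since these are critical values of analytic functions on compact intervals. So $P(\mathcal T)\psi=0$.

After applying a spectral projection, we may assume that $\psi$ is a unit vector in $P(K)\mathcal H$, with $K$ compact and disjoint from $\mathcal T$. By compactness there is $0<\theta<\kappa$ with the following property:

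(∗) If $k\in\bar V_a$, $k'\in\bar V_b$ and $(\lambda_a(k)+\lambda_b(k'),k+k')$ is within $2\theta$ of $K$, then $\lambda_a'([k-2\theta,k+2\theta])$ and $\lambda_b'([k'-2\theta,k'+2\theta])$ are disjoint.

*Step 2: an escaping sequence.* Let $A$ be local with $\omega(A)=0$, and let $\mu_k$ be its scalar measure as in §5. The $U$-cyclic subspace of $A\Omega$ is $L^2(d\mu_k\,dk)$. Let $u(E,k)$ be the projection of $\psi$ onto it. Then
$$F(A,\psi_t)=\int\Big|\int e^{-iEt}u(E,k)\,d\mu_k(E)\Big|^2dk .$$
Since $\psi\perp\mathcal H_b$, the function $u$ vanishes on the Borel set $\{(E,k):\mu_k(\{E\})>0\}$. By Wiener's theorem and dominated convergence, the time average of $F(A,\psi_t)$ tends to $0$. A diagonal choice gives $t_j\to\infty$ such that $\psi_{t_j}$ is escaping.

*Step 3: splitting operators.* Call $A\in\mathfrak A_c$ *high* if $\operatorname{Sp}A\subset\{E>E_1\}$. Call it *elementary* if $\operatorname{diam}\operatorname{Sp}A<\theta$ and $A\Omega\ne0$ has spectral support in the graph of one $\lambda_a$ over $V_a$. In that case $\operatorname{Sp}A$ meets this graph, so it lies in $\{E>\Delta-\theta\}$.

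We claim that, for $A\in\mathfrak A_c$ with $\omega(A)=0$, the vector $A\Omega$ is a finite sum of vectors $A'\Omega$ with $A'$ high or elementary.

By a partition of unity it suffices to treat $A[f]\Omega$, where $f$ has small support inside one rectangle. In the notation of (13), the Fourier coefficients $\langle A_i(x)\Omega,A[f]\Omega\rangle$ of $T^*A[f]\Omega$ decay rapidly, by (F2). So the components $w_a$ lie in $C_c^\infty(V)$. Take $\tilde f=1$ on $\operatorname{supp}f$, with slightly larger support. The $a$-th component of $A[f]\Omega$ is then
$$\sum_iA_i[\tilde f\,w_au_i^a]\,\Omega .$$
If this vector is nonzero, the operator creating it is elementary. This proves the claim.

*Step 4: the contradiction.* By Lemma 6 and Step 3, some high or elementary $A$ satisfies $\sum_x\|A(x)^*\psi_{t_j}\|^2\not\to0$. Let $\zeta_{j,x}$ be the part of $A(x)^*\psi_{t_j}$ orthogonal to $\Omega$. The parts along $\Omega$ contribute $F(A,\psi_{t_j})\to0$, so
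$$\sum_x\|\zeta_{j,x}\|^2\not\to0.\tag{16}$$

If $A$ were high, $\zeta_{j,x}$ would have energy at most $\Delta-\kappa$ and would vanish. So $A$ is elementary, and $\zeta_{j,x}\in P(K_1)\mathcal H$.

Apply Proposition 7 to $K_1$. Replace its operators $A_i$ by $A_i[f]$ with $f=1$ on $K_1$, and split these as in Step 3. The high terms create vectors orthogonal to $P(K_1)\mathcal H$. We obtain finitely many elementary $B$ with
$$\sum_x\|\zeta_{j,x}\|^2\le C\sum_B\sum_xF(B,\zeta_{j,x})=C\sum_B\|\mathcal J_{A,B}^*\psi_{t_j}\|^2 .$$

A term on the right vanishes unless $\operatorname{Sp}A+\operatorname{Sp}B$ meets $K$. If it does meet $K$, then (∗) lets us choose $\chi_1,\chi_2$ equal to $1$ near the momentum projections of $\operatorname{Sp}A$ and $\operatorname{Sp}B$, with disjoint velocity intervals. Then $\mathcal J\chi=\mathcal J$, and the term tends to $0$ by Lemma 8.

This contradicts (16). The incoming case is identical, with $t\to-\infty$. ∎

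### 6.3 Proof of Theorem 2(b)

We use a Feynman-type clock. The one-site basis consists of an empty state $0$, two walls $\mathsf a,\mathsf b$, and two heads $\mathsf R,\mathsf L$. Let $N$ count the nonempty sites. Let $\Theta$ be the sum of all translates of the following moves, in both directions and with amplitude $1$:
$$\mathsf R0\leftrightarrow0\mathsf R,\qquad 0\mathsf L\leftrightarrow \mathsf L0,\qquad \mathsf{aL}\leftrightarrow \mathsf{aR},\qquad \mathsf{Rb}0\leftrightarrow0\mathsf{Lb}.$$
Put $H=MN+\Theta$ with $M>2$.

The moves conserve $N$, and in any configuration each head takes part in at most two of them. So $H\ge(M-2)N$. Lemma 9 below, with $\beta=\mathrm{id}$, shows that the empty state is the only ground state. A lone head has dispersion $M+2\cos k$, so $\Delta=M-2$.

Let $\psi$ be the configuration $\mathsf{aLb}$ at the origin. The configurations reachable from it form a half-line:
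$$\mathsf{aLb}\;-\;\mathsf{aRb}\;-\;\mathsf a0\mathsf{Lb}\;-\;\mathsf{aL}0\mathsf b\;-\;\mathsf{aR}0\mathsf b\;-\;\mathsf a0\mathsf{Rb}\;-\;\mathsf a00\mathsf{Lb}\;-\cdots$$
The head bounces between the walls and pushes $\mathsf b$ one step per round trip. Thus the $n$-th configuration has width $O(\sqrt n)$.

On this half-line, $H$ is $3M$ plus the adjacency operator. Translates of the half-line are mutually orthogonal. So the spectral measure of $\psi$ is a semicircle law in $E$ times $dk$. Consequently $\psi\perp\mathcal H_b$, and $\psi$ has energy at most $3\Delta+8$. For large $M$ this is below $(3+\epsilon)\Delta$.

Truncating the series for $e^{-it\Theta}\psi$ at order $10t$ gives
$$e^{-itH}\psi=C_t\Omega+O(t^{-\infty}),$$
where $\|C_t\|=O(1)$ and $C_t$ is supported within $O(\sqrt t)$ of the origin.

Take $n\ge2$ packets with disjoint velocity intervals. By non-stationary phase, the $A_i^t$ have norm $O(t)$ and commute up to $O(t^{-\infty})$. Some velocity interval, say the $i$-th, misses $0$. For this packet,
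$$(A_i^t)^*C_t\Omega=[(A_i^t)^*,C_t]\Omega=O(t^{-\infty}).$$
Hence $\langle e^{-itH}\psi,A_1^t\cdots A_n^t\Omega\rangle\to0$, and $\psi\perp\mathcal H_n^{\rm out}$. ∎

## 7. Stability: proof of Theorem 3

We use the notation of §3. The first lemma needs only the product structure there, and not (U).

**Lemma 9.** *Let $(W_x)$ be a uniform family of self-adjoint elements of $\mathcal Z$, with $\sum_xW_x\ge cN$ on $\mathcal D$ and $c>0$. Then $\omega$ is the only state $\varphi$ satisfying $\sum_x\varphi(A^*[W_x,A])\ge0$ for all $A\in\mathfrak A_\infty$.*

*Proof.* Let $I$ be a finite interval. Let $u_j\in\mathfrak B_I$ be matrix units sending the vectors of an orthonormal basis to the vacuum vector. Then $\sum_ju_j^*Au_j=\mathbb E_{I^c}(A)$. Applying the hypothesis on $\varphi$ to the $u_j$ gives
$$\sum_x\varphi(\mathbb E_{I^c}W_x-W_x)\ge0.$$
Compressing $\sum_xW_x\ge cN$ to $\mathfrak B_I\Omega$ gives $\sum_x\mathbb E_IW_x\ge cN_I$. Adding these and using (4),
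$$c\,\varphi(N_I)\le\sum_{x,r}\varphi\big((\mathbb E_I+\mathbb E_{I^c}-\mathrm{id})W_{x,r}\big)\le2{\sum_{x,r}}'\,\|W_{x,r}\|\,\varphi(N_{\Lambda_{x,r}}).$$
The last sum runs over the balls meeting both $I$ and $I^c$.

There are at most $4r$ such balls of radius $r$, so the sum is bounded uniformly in $I$. Thus $\varphi(N)<\infty$. The unrestricted sum therefore converges, and the restricted one tends to $0$ as $I\uparrow\mathbb Z$. Hence $\varphi(N)=0$, which means $\varphi=\omega$. ∎

We now use quasi-adiabatic continuation [HW] to reduce stability to a relative form bound, as in [BHM, MZ, DS]. Proposition 5 supplies that bound.

**Perturbations of finite support.** For finite $\Lambda$, put $v=\sum_{x\in\Lambda}v_x$ and $H_s=H+sv$, with dynamics $\alpha^s_t$. Let $[0,s_*]\subset[0,1]$ be the largest interval on which $H_s$ has a simple lowest eigenvalue and gap at least $\Delta/2$. With $w(t)=1_{t>0}-\int_{-\infty}^tg$, put
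$$G(s)=\int w(t)\,\alpha_t^s(v)\,dt,\qquad \bar v_x(s)=\int g(t)\,\alpha_t^s(v_x)\,dt.$$
Integration by parts gives $i[H_s,G(s)]=\sum_{x\in\Lambda}\bar v_x(s)-v$. So the unitaries defined by $\dot u_s=iG(s)u_s$ and $u_0=1$ satisfy
$$\frac d{ds}\,u_s^*H_su_s=\sum_{x\in\Lambda}y_x(s),\qquad y_x(s)=u_s^*\bar v_x(s)u_s .$$

For $s\le s_*$, the Fourier support of $g$ makes the ground vector of $H_s$ an eigenvector of each $\bar v_x(s)$. By first-order perturbation theory, the ground projection of $u_s^*H_su_s$ is therefore constant in $s$. It projects onto $\Omega$, and so $\Omega$ is an eigenvector of each $y_x(s)$. Integrating,
$$u_s^*H_su_s=H+\sum_{x\in\Lambda}W_x+\text{const},\qquad W_x=\int_0^s\big(y_x(s')-\omega(y_x(s'))\big)\,ds'\in\mathcal Z .$$

By (F1), $\|W_x\|_{m,x}\le C_m\epsilon$ for $\epsilon\le1$, uniformly in $x$, $s$ and $\Lambda$. Then (5) and Proposition 5 give
$$\pm\sum_xW_x\le C\epsilon H.\tag{17}$$
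So the gap of $H_s$ is at least $(1-C\epsilon)\Delta$. If $C\epsilon_0<1/2$, continuity forces $s_*=1$.

**The limit $\Lambda\uparrow\mathbb Z$.** Take $s=1$ and put $\gamma_\Lambda(A)=u_1^*Au_1$. By the uniform bounds and precompactness, along a subsequence all $W_x$, and all $\gamma_\Lambda^{\pm1}(A)$ with $A$ local, converge in every norm $\|\cdot\|_m$. The limit $\gamma$ is an automorphism, and $\gamma^{\pm1}$ are continuous on $\mathfrak A_\infty$. The limiting $W_x$ obey the same bounds, and hence (17).

The derivation $\delta'$ of the perturbed chain satisfies
$$\gamma\,\delta'\,\gamma^{-1}=\sum_x[\,e(x)+W_x,\ \cdot\ ]\quad\text{on }\mathfrak A_\infty,$$
because the corresponding identity holds for each $\Lambda$. Moreover, on $\mathcal D$,
$$\sum_x(e(x)+W_x)\ge(1-C\epsilon)H\ge\tfrac c2N.$$
By Lemma 9, $\omega\circ\gamma$ is the only ground state of $\delta'$. The first inequality shows that its gap is at least $(1-C\epsilon)\Delta$. ∎
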